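\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand\Z{\mathbb Z}\newcommand\R{\mathbb R}\newcommand\Q{\mathbb Q}
\renewcommand\P{\mathbf P}\newcommand\E{\mathbf E}\newcommand\1{\mathbf 1}
\newcommand\ep{\varepsilon}\newcommand\X{\mathcal X}\newcommand\CG{\mathcal G}
\newcommand\CV{\mathcal V}\newcommand\ii{\mathsf i}\newcommand\tO{\widetilde O}
\newcommand\ty{\mathfrak t}\newcommand\be{\mathbf e}
\DeclareMathOperator\dv{div}\DeclareMathOperator\sq{sq}\DeclareMathOperator\nc{nc}
\DeclareMathOperator\spr{sp}\DeclareMathOperator\dist{dist}\DeclareMathOperator\diag{diag}
\DeclareMathOperator\vol{vol}\DeclareMathOperator\Aut{Aut}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}\newtheorem{cor}[equation]{Corollary}

\begin{document}
\title{The full distribution of the sandpile group of a random graph}
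\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine in total variation the distribution of the whole sandpile group of the random graph $G(n,q)$, for fixed $q$. It is a Cohen--Lenstra type weight multiplied by a log-normal density in the order. The arithmetic part of the theorem has a stretched exponential error. As a consequence, the number of spanning trees is prime with probability asymptotic to $0.7935\ldots/(n\log n)$.
\end{abstract}
\maketitle

\section{Introduction}

Delete a row and the matching column from the Laplacian of a connected graph $G$. The cokernel of what remains is the sandpile group $S_G$, and its order $\tau(G)$ counts the spanning trees of $G$. In response to a question of Lorenzini \cite{Lo}, Nguyen and Wood \cite{NW} proved that for $G\in G(n,1/2)$ this group is cyclic with limiting probability
$$c_*=\prod_{i\ge1}\zeta(2i+1)^{-1}\approx .7935.$$
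Cyclicity is one property of a random group that has $n^{(1+o(1))n}$ likely values. We find its entire distribution. For a finite abelian group $B$ put
$$\mu(B)=\frac{\#\{\text{perfect symmetric pairings }B\times B\to\Q/\Z\}}{|B|\,|\Aut B|}.$$
Thus $\mu(B)\le1/|B|$, with equality if $B$ is cyclic.

\begin{theorem}\label{main}
Fix $0<q<1$ and let $G\in G(n,q)$. Let $\varphi_n$ be the normal density with mean $\log(n^{n-2}q^{n-1})-(1-q)/q$ and variance $2(1-q)/q$. Then, summing over all finite abelian groups,
$$\lim_{n\to\infty}\sum_B\big|\P(S_G\simeq B)-c_*\mu(B)\varphi_n(\log|B|)\big|=0.$$
\end{theorem}

Summing over cyclic $B$ recovers the theorem of Nguyen and Wood. If we do not replace the coarse distribution of $\log\tau(G)$ by its Gaussian limit, the error becomes far smaller.

\begin{theorem}\label{fine}
Fix $0<q<1$ and a sufficiently small $\alpha>0$. Put $\delta=64^{-\lfloor n^\alpha\rfloor}$ and $g_n(u)=(2\delta)^{-1}\P(|\log\tau(G)-u|\le\delta)$. Then for some $c>0$,
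$$\sum_B\big|\P(S_G\simeq B)-c_*\mu(B)g_n(\log|B|)\big|=O(e^{-cn^\alpha}).$$
\end{theorem}

This precision gives access to rare events, such as $S_G$ being simple.

\begin{cor}\label{prime}
For fixed $q$,
$$\P(\tau(G)\text{ is prime})=\frac{c_*+O(n^{-1/3})}{n\log(qn)}.$$
Moreover, $\tau(G)$ has an even number of prime factors, counted with multiplicity, with probability $\frac12+O(e^{-cn^\alpha})$.
\end{cor}

\subsection{Past work}
The weights $\mu$ were predicted by Clancy, Kaplan, Leake, Payne and Wood \cite{CKLPW}. Wood \cite{W} proved that they govern any fixed finite set of Sylow subgroups of $S_G$. Her theorem has been extended to pairings by Hodges \cite{H}, to regular graphs by M\'esz\'aros \cite{Me}, and to sparse graphs by Jung, Lee and Yu \cite{JLY}. Shen \cite{Sh} obtained rates of convergence for symmetric matrices at fixed primes. The closest earlier work is \cite{NW}. It finds the distribution of the rank modulo each prime up to $\exp(n^c)$, and shows that the corank is at most one at all larger primes. It leaves open which of the larger primes divide $\tau(G)$. On the real side, Janson \cite{J} proved that $\log\tau(G)$ is asymptotically normal, in the weak sense, with the mean and variance above.

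\subsection{Proof methods}
We add the vertices one at a time, and show that the neighborhood of a new vertex is essentially uniform in the current group. The difficulty is that a neighborhood has only $n$ random bits, while the group has about $n^n$ elements.
\begin{itemize}
\item (Harmonic vectors, Section \ref{S4}.) A net argument shows that large harmonic functions on $G$ are far from integral. It follows Rudelson and Vershynin \cite{RV,V}.
\item (Entropy, Section \ref{S5}.) A neighborhood is a sum of unit vectors. Once its vertex has been added, it is exchanged for a single unit vector. So on average summation gains no entropy, and hence neither do long sums of dilates. But those are uniform, so the entropy was nearly maximal to begin with. We use entropic sumset calculus \cite{KV,T}, Bukh's dyadic treatment of dilates \cite{Bu}, and decorrelation by conditioning on samples \cite{Mo}.
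\item (Equidistribution, Section \ref{S6}.) A second moment argument removes the remaining loss.
\item (Size of the group, Section \ref{S7}.) We smooth $\log\tau(G)$ one scale at a time.
\end{itemize}
Reshuffling the neighbors of two vertices, and watching only the primes that divide the current minor, are taken from \cite{NW}. The comparison with a Haar chain follows Maples \cite{Ma} and Shen \cite{Sh}.

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from a real number to $\Z$. The letter $\ell$ is a prime, $\dv(m)$ is the number of divisors of $m$, and $\sq(m)$ is its square-full part. Put $\X=n^n$.

A \emph{form} is a finite abelian group $A$ with a perfect symmetric pairing to $\Q/\Z$. We set $Q(y)=\langle y,y\rangle$, and $\nc(A)$ is $|A|$ divided by the exponent of $A$. Wall \cite{Wa} showed that every form is an orthogonal sum of forms on groups $\Z/\ell^k$ and $(\Z/2^k)^2$. There are $O(1)$ forms on each of these, so there are $e^{O(\sqrt k)}$ forms of order $\ell^k$. Hence there are $\X^{o(1)}$ forms of each order up to $\X$, and
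\begin{equation}\label{mass}
\sum_{|A|\le\X}\nc(A)^{1/3}/|A|\le n^{O(1)}.
\end{equation}

Our integer parameters are $M=n^{a+o(1)}$, $t=n^{\alpha+o(1)}$ and $w=Mt^5$. Here $a>0$ is small in terms of $q$, and $\alpha>0$ is small in terms of $a$. Put $\ep=2^{-t}$ and $N=\ep^{-2}$. An event is \emph{overwhelming}, or holds \emph{w.o.p.}, if it fails with probability $O(e^{-ct})$. We write $\tO(Y)$ for $O(t^{O(1)}Y)$ with an absolute exponent, and we omit immaterial floors.

\subsection{Laplacian sampling}
The vertices are $0,\dots,n-1$, and $0$ is the sink. For $V\subset[n-1]$ let $L_V$ be the principal submatrix of the Laplacian, and let $\tau_V=\det L_V\le\X$. Let $A_V$ be its cokernel, with the pairing $u^TL_V^{-1}u'$, and let $S^V$ be its Schur complement in $L_{[n-1]}$. For $p\notin V$, let $x_p\in\{0,1\}^V$ be the neighborhood of $p$ and $y_p\in A_V$ its class. An integer subscript $i$ stands for $V=[i]$.

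By standard concentration, outside probability $O(e^{-cw^2})$ the nonzero Laplacian eigenvalues are $qn+O(w\sqrt n)$. We work on this event. By interlacing, $L_V^{-1}$ has norm $O(1)$, and $\tau_V=\X^{1+o(1)}$ if $|V|\sim n$.

Let $P$ be disjoint from $V$ and put $S=S^V_{PP}$. The map $u\mapsto([u_V],u_P+(x_p^TL_V^{-1}u_V)_p)$ identifies $\Z^{V\cup P}$, modulo the columns indexed by $V$, with
$$\Gamma=\{(y,W)\in A_V\times\Q^P:W_p\equiv\langle y,y_p\rangle\bmod1\}.$$
Column $p$ maps to $(-y_p,S\be_p)$, and the pairing of $A_{V\cup P}$ pulls back to
\begin{equation}\label{pair}
\langle y,y'\rangle+W^TS^{-1}W'.
\end{equation}
In particular, $A_{i+1}$ is determined by $A_i$, $y=y_{i+1}$ and $s=\tau_{i+1}/\tau_i$. We call any pair $(y,s)$ with $0<s\equiv-Q(y)\bmod1$, or the form it determines, a \emph{child} of $A_i$.

Say that $P$ \emph{generates} if the $y_p$, $p\in P$, generate $A_V$. Equivalently, the unit vectors $\be_p$ generate $A_{V\cup P}$. Then $W$ determines $y$, so $\Gamma$ is the lattice $\Z^P+S\Z^P$, of covolume $1/\tau_V$. In this case $A_V=\Gamma/\Z^P$ and $A_{V\cup P}=\Gamma/S\Z^P$, and $S$ determines both forms.

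Finally, let $\Omega$ be the last $w$ vertices, $V_0=[n-1]\setminus\Omega$, and $E$ the graph induced on $\Omega\cup\{0\}$. Then $S^{V_0}$ is the reduced Laplacian of $E$ plus a matrix $\mathsf R$ independent of $E$. For a power $\eta$ of $\ep$, let $[z]_\eta$ be the cube containing $z$ in a grid of mesh $\eta$. All grids are translated independently and uniformly at random, and we always condition on the translations. The \emph{coarse data}
$$\omega=\big(E,\ [\mathsf R]_\ep,\ \lfloor\ep^{-1}\log\tau_{V_0}\rfloor\big)$$
determine $S^V$ and $\log\tau_V$ to within $n^{O(1)}\ep$ for every $V\supset V_0$.

\section{Proof of the global statistics from the main inputs}

The central input says that a new vertex is uniform in the current group, except that $Q(y)$ may have a smooth bias.

\begin{prop}\label{step}
Let $n-1-M/2\le i\le n-2$. Let $F(A,y,\omega)$ be bounded by $1$ and invariant under isomorphisms of $(A,y)$. Then
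$$|\E F(A_i,y_{i+1},\omega)|\le\E\sum_{|k|\le N}\big|\E_{y\in A_i}F(A_i,y,\omega)e(kQ(y))\big|+O(e^{-ct}).$$
\end{prop}

\begin{prop}\label{flat}
Let $i\ge n-M/4$ and $K=\exp(t^4)$. W.o.p.\ $A_i$ has rank at most $2t$, both $\dv(\tau_i)$ and $\sq(\tau_i)$ are at most $K$, and $\tau_i$ takes a value $d$ whose probability is at most $K/d$.
\end{prop}

\begin{prop}\label{real}
We have $\int|g_n-\varphi_n|\to0$.
\end{prop}

We first count children. Suppose that $|A|=d_1d_2=\X^{1+o(1)}$, where $d_2$ is odd, square-free and coprime to $d_1$. Fix the $d_1$-component of $y$. This confines the order $m=|A|s$ of the child to one class modulo $d_1$. For $m$ in that class, the number of children of order $m$ is
\begin{equation}\label{children}
\prod_{\ell\mid d_2}\Big(1\pm\Big(\frac m\ell\Big)\Big)=1+\sum_{1<g\mid d_2}\pm\Big(\frac mg\Big),
\end{equation}
with signs depending only on $A$. A sum of $H$ consecutive values of a nonprincipal character modulo $g$ is $O(g^{1/2}\log g)$ by P\'olya--Vinogradov, and $O(H^{1/2}g^{3/16+o(1)})$ by Burgess \cite{Bur}. So if $d_1=\X^{o(1)}$, the orders are equidistributed, with error $\X^{1/2+o(1)}$, in intervals and in progressions with difference coprime to $d_2$.

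The \emph{type} of a nonsingular symmetric matrix over $\Z_\ell$ is its cokernel form together with its determinant modulo squares of units. Adding a Haar random row and column gives a Markov chain on types, in which $y$ is uniform and $s$ is Haar on $-Q(y)+\Z_\ell$. Put $c_\ell=\prod_{i\ge1}(1-\ell^{-2i-1})$.

\begin{lemma}\label{haar}
This chain has a stationary law $\pi_\ell$ under which the group is $B$ with probability $(1-1/\ell)c_\ell\mu(B)$, and the unit class of the determinant is uniform and independent of the group. From rank at most $r$, after $2r$ steps the chain is within $O(\ell^{-r/4})$ of $\pi_\ell$.
\end{lemma}
\begin{proof}
Let $Y_r$ be a Haar symmetric matrix of size $r$. The values $v^TY_rv\bmod\ell$ are pairwise independent for nonproportional $v\bmod\ell$. By Chebyshev's inequality and $GL_r$-invariance, conditioning on $(Y_r)_{11}$ being a unit changes the law of the type by $O(\ell^{-r/3})$. After this conditioning, the type is that of $u\oplus Y_{r-1}$ with $u$ a Haar unit. So the types converge at this rate, and the limit has a uniform unit class. The limiting law of the group is the stated one by \cite[Theorem 2]{CKLPW} and \cite[Corollary 9.2]{W}.

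From a general starting matrix, split off a unimodular block, leaving a block of size at most $r$ that vanishes modulo $\ell$. Its new border has full rank modulo $\ell$ with probability $1-O(\ell^{-r})$. The result is then congruent to a unimodular matrix plus an independent $Y_{r'}$ with $r'\ge r$.
\end{proof}

\begin{lemma}\label{local}
For any set of primes with product at most $e^t$, the joint law of $\omega$ and the types of $L_{n-2}$ at these primes is within $O(e^{-ct})$ of $\mathrm{law}(\omega)\times\prod\pi_\ell$.
\end{lemma}
\begin{proof}
We compare each of the last $4t$ steps with a Haar step. Given $y$, choose $s$ in the unit interval around the value predicted by $\omega$. Let $F$ be a bounded function of $\omega$ and the types of the child, minus its mean under a Haar step.

Put the given primes, $2$ and $\sq(\tau_i)$ into $d_1$. Then $d_1\le\exp(t^5)$ w.o.p., by Proposition \ref{flat}. Discard the negligible fraction of orders $m$ divisible by some $\ell^{\sqrt n}$. For the others, the types are determined by the $d_1$-component of $y$ and by $m$ modulo $d_1\prod\ell^{3\sqrt n}=\X^{o(1)}$. Since $e(kQ(y))=e(-km/\tau_i)$, equidistribution gives $|\E_yF\,e(kQ)|\le e^{-n^{1/3}}$ for $|k|\le N$. Apply Proposition \ref{step} at each step, and then Lemma \ref{haar}.
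\end{proof}

\begin{proof}[Proof of Theorem \ref{fine}]
Take $t=\lfloor n^\alpha\rfloor$, so that $\delta=N^{-3}$. Put $\nu(B)=c_*\mu(B)g_n(\log|B|)$. The multiplicative function $h(m)=m\sum_{|B|=m}\mu(B)$ equals $1*h'$, where $h'$ is supported on square-full integers, $|h'(m)|\le m^{o(1)}$, and $\sum h'(m)/m=1/c_*$. Hence
\begin{equation}\label{hsum}
\sum_{m\le x}c_*h(m)=x+O(x^{2/3}),
\end{equation}
and $\nu$ has mass $1+O(e^{-ct})$. It therefore suffices to prove $\E f(S_G)\le\nu(f)+O(e^{-ct})$ for $0\le f\le1$. By Proposition \ref{flat} we may suppose that $f(B)=0$ when $\sq(|B|)>K$.

\emph{Step 1: the last vertex.} Let $\bar f(A,u)$ be $(2\delta e^u)^{-1}$ times the sum of $f$ over the children of $A$ with $|\log m-u|\le\delta$. Take
$$F(A,y,\omega)=f(\text{child})-\bar f(A,\log|A|s),$$
with $s$ chosen as above. The function $e(-ks)$ varies by $O(Nn\delta)$ over each averaging interval. Exchanging the two sums and using equidistribution gives $\E_yF\,e(kQ)=O(Nn\delta)$. By Proposition \ref{step},
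$$\E f(S_G)=\E\bar f(A_{n-2},\log\tau(G))+O(e^{-ct}).$$
Let $\omega'$ be the coarse data defined with $t'=t^7$ in place of $t$. At a cost of $O(\delta)$, we replace $\log\tau(G)$ by a point $u\in\delta^2\Z$ that is within $2\delta^2$ of it and determined by $\omega'$.

\emph{Step 2: large primes.} Put $z=\exp(t^5)$. Let $\ty$ record the types of $L_{n-2}$ at the primes $\ell\le z$ dividing $\tau_{n-2}$, and let $d_1$ be the $z$-smooth part of $\tau_{n-2}$. On the event of Proposition \ref{flat}, formula \eqref{children} gives
$$\bar f(A,u)=\frac1{2\delta e^u}\sum_{|\log m-u|\le\delta}F_\ty(m)\Big(1+\sum_{1<g\mid d_2}\pm\Big(\frac mg\Big)\Big),\qquad F_\ty(m)=\sum_{|B|=m}f(B)\prod_{\ell\le z}r_\ell(B_\ell,m).$$
Here $r_\ell$ counts the $\ell$-components of $y$ that give order $m$ and Sylow subgroup $B_\ell$. It is also the density at $m\in\Z_\ell$ of the determinant after one Haar step, on the event that the group is $B_\ell$.

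We have $F_\ty\le2K^2$. There are $K^{O(1)}$ choices of $u$, and $K^{O(1)}$ choices of $\ty$ for each $d_1$. On our event, the probability that $d_1g\mid\tau_{n-2}$ is at most $Kn^2/(d_1g)$. By Cauchy--Schwarz, the expected contribution of all $g>1$ is at most
$$K^{O(1)}\max\Big(\E_m\Big|\sum_{z<g\le\X}\pm\frac1g\Big(\frac mg\Big)\Big|^2\Big)^{1/2}\le K^{O(1)}\big(z^{-1}+\X^{-1/9}\big)^{1/2}.$$
The maximum is over $u$ and the signs, and $g$ is odd and square-free. We used Burgess's bound for the off-diagonal terms, whose moduli are at most $\X^2$. This contribution is negligible.

\emph{Step 3: small primes.} Under $\pi=\prod_{\ell\le z}\pi_\ell$ we have $\pi(\ell\mid d_1)=O(1/\ell)$ and $\E d_1^{1/\log z}=(\log z)^{O(1)}$. So $d_1\le z^t$ w.o.p. For each such $\ty$, expand the condition that no other $\ell\le z$ divides $\tau_{n-2}$ by Bonferroni's inequalities to depth $t$. The total truncation error under $\pi$ is $(\log z)^{O(1)}O(\log\log z)^t/t!$. There are $z^{O(t)}$ terms, and Lemma \ref{local} evaluates each with error $O(e^{-ct'})$.

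Thus we may take $\ty$ to be independent of $\omega'$, with law $\pi$. This is legitimate because the remaining term $g=1$ is bounded when $d_1\le z^t$. By stationarity, $\E_{\pi_\ell}r_\ell(B_\ell,m)=c_\ell|B_\ell|\mu(B_\ell)$. Since $\prod_{\ell\le z}c_\ell=c_*+O(1/z)$, we obtain $\E f(S_G)\le\nu(f)+O(e^{-ct})$ from \eqref{hsum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{prime}]
The function $g_n$ has total variation at most $1/\delta$. Partial summation with \eqref{hsum} and Proposition \ref{real} gives Theorem \ref{main}. Similarly, the prime number theorem with error $O(xe^{-c\sqrt{\log x}})$ gives
$$\sum_\ell \frac{g_n(\log\ell)}\ell=\int_n^\infty \frac{g_n(u)}u\,du+O(e^{-ct}),$$
and $\log\tau(G)=n\log(qn)+O(w\sqrt n)$ w.o.p. For the parity statement, the Liouville function $\lambda$ satisfies $\sum_{m\le x}\lambda(m)=O(xe^{-c\sqrt{\log x}})$, and hence so does $\lambda h=\lambda*\lambda h'$.
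\end{proof}

\section{Treatment for principal minors: ranks and divisors}

\begin{lemma}\label{rank}
Fix disjoint $V,P\subset[n-1]$, and let $r,|P|\le\sqrt n$. The rank of $A_V$ exceeds $2r$ with probability at most $n^3e^{-cr}$. The set $P$ fails to generate with probability at most $n^4e^{-c|P|}$.
\end{lemma}
\begin{proof}
Given $L_i$, the entries of $x_{i+1}$ are independent. Each has mean equal to the proportion of outside vertices adjacent to the corresponding vertex. Except with probability $n^2e^{-cr}$, these means stay bounded away from $0$ and $1$ while $n-i\ge r$. Then $x_{i+1}$ lies in a given subspace of codimension $r$ modulo $\ell$ with probability at most $e^{-cr}$. If it avoids the column space of $L_i$, the corank drops. Take a union bound over $i$ and the $O(n\log n)$ primes dividing $\tau_i$. Since coranks change by at most one at each step, the first claim follows.

For the second claim, expose half of the $y_p$ in turn. Each escapes a given proper subspace of $A_V/\ell A_V$ with probability at least $c$. Apply Chernoff's bound and the first claim, with $r$ a small multiple of $|P|$.
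\end{proof}

If $A$ has exponent $d$, then $|\E_ye(kQ(y))|^2\le|A[2k]|/|A|\le\gcd(2k,d)/d$. By Parseval and Cauchy--Schwarz, for every finite set $T$,
\begin{equation}\label{collision}
\P_{y\in A}(Q(y)\in T)^2\le2|T|\nc(A)\dv(|A|)/|A|.
\end{equation}

\begin{lemma}\label{zero}
Let $D\ge t$. For $i_0\le i<i_0+t^2$, let $\mathcal H_i$ be a random variable determining $A_i$ up to isomorphism. Suppose that, for every $\mathcal H_i$-measurable automorphism-invariant subset of $A_i$ of density at most $e^{-D}$, w.o.p.\ $y_{i+1}$ avoids it. Then for $i\ge i_0+t^2/2$, w.o.p.\ $\tau_{i+1}$ avoids any given $\mathcal H_i$-measurable set of integers $m$ with $\sum1/m\le\exp(-t^2D)$.
\end{lemma}
\begin{proof}
Let $d_1\ge d_2\ge\cdots$ be the invariant factors of $A_i$, and put $n_k(A_i)=\prod_{j>k}d_j$. Bring $L_i$ to Smith form inside $L_{i+1}$, and call the new column and row $b$ and $b'$. The minor with rows $1,k+2,\dots,i+1$ and columns $2,k+2,\dots,i+1$ is $\pm b_1b_2'n_{k+1}(A_i)$. We are free to add $d_1$ to $b_1$ and $d_2$ to $b'_2$. So for $k\ge1$,
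$$n_k(A_{i+1})\le\gcd(b_1,d_1)\gcd(b'_2,d_2)\,n_{k+1}(A_i).$$
For uniform $y$, both $b_1\bmod d_1$ and $b'_2\bmod d_2$ are uniform. Also $\E_b\gcd(b,d)^{1/\log n}=(\log n)^{O(1)}$ for $d\le\X$. By hypothesis, each step therefore loses a factor at most $\exp(O(D\log n))$ w.o.p. The rank is at most $2t$, so after $2t$ steps $\nc(A_i)\le\exp(O(tD\log n))$.

Since $\tau_{i+1}\le n\tau_i$, \eqref{collision} shows that w.o.p.\ $\tau_{i+1}$ avoids any given set with
$$\sum1/m\le\big(2ne^{2D}\nc(A_i)\dv(\tau_i)\big)^{-1}.$$
As $\sum_{m\le\X}\dv(m)^2/m=n^{O(1)}$, this gives $\dv(\tau_{i+1})\le\exp(O(tD\log n))\dv(\tau_i)^{1/2}$ w.o.p. After $t$ more steps $\dv(\tau_i)\le\exp(O(tD\log n))$, and the last display proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Proposition \ref{step}, applied to indicator functions, gives the hypothesis of Lemma \ref{zero} with $e^D=N^2$. Each of the three excluded sets of values has $\sum1/m\le n^{O(1)}K^{-1/2}$. The rank bound is Lemma \ref{rank}.
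\end{proof}

\section{Treatment for harmonic vectors: absence of arithmetic structure}\label{S4}

Put $\kappa=q^2(1-q)^2$, $\gamma=\kappa/30$ and $\rho=n^{\gamma/4}$. We take $a$ much smaller than $\gamma\kappa$, so that $\rho\ge w^8$. For $z\in\R^k$ define
$$\spr(z)=\min_\beta|z-\beta\1|/\sqrt k,\qquad\dist_U(z)^2=\min_\beta\sum_{i\in U}\|z_i-\beta\|^2.$$

\begin{lemma}\label{dio}
Let $n/2\le k\le n$, and let $L$ be the Laplacian of $G(k,q)$ plus $\diag b$, where $0\le b_i\le w+1$. Fix $U\subset[k]$ with $|U|\ge\kappa k$. Fix a space $\CV\ni\1,b$ of dimension at most $w+2$, on which $|y|_\infty\le w|y|/\sqrt k$. Restrict to the overwhelming event that $\Xi=L-q(kI-\1\1^T)$ has norm at most $w\sqrt n$. Then every $z$ with $Lz\in\CV$ is within $O(w\spr(z))$ of $\CV$. Outside probability $e^{-n}$, every such $z$ with $n^\gamma\le\spr(z)\le\exp(w^7)$ has $\dist_U(z)>\rho$.
\end{lemma}
\begin{proof}
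The mean-zero part $z_0$ of $z$ satisfies $qkz_0=Lz_0-\Xi z_0$. This gives the first claim, and also $|z_0|_\infty=O(w\sigma)$, where $\sigma=\spr(z)$.

Take a counterexample with $\sigma$ minimal. After adding a constant, $z=Z+\zeta$ with $Z$ integral, $|Z|=O(\sigma\sqrt n)$, $|\zeta|_\infty\le1/2$ and $|\zeta_U|\le\rho$. Let
$$\mathcal E=\{|\phi|\le n^{-1/2}:\dist_{[k]}(\phi Z)\le\rho/2\}.$$
By minimality, $|\phi|\le n^\gamma/\sigma$ on $\mathcal E$. If two points of $\mathcal E$ differ by $\psi\le c/(w\sigma)$, then $\psi z_0$ has small entries, so $\psi\sigma\sqrt k\le2\rho$. Thus for $h\ge\sqrt n$,
\begin{equation}\label{peaks}
\operatorname{meas}(\mathcal E\cap[-1/h,1/h])\ll\frac\rho{\sigma\sqrt n}\big(1+w\min(n^\gamma,\sigma/h)\big).
\end{equation}
Next, $LZ=y-qk\zeta-\Xi\zeta$ with $y\in\CV$. So every entry of $LZ-y$ is $O(wn)$, and at least $|U|/2$ entries are $O(\rho\sqrt n)$.

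We take a union bound over $Z$ satisfying \eqref{peaks}. There are $e^{O(n)}$ choices for the dyadic size of $\sigma$, for those entries, and for $y$ up to distance one. There are $O(1+w\sigma/\sqrt n)^k$ choices for $Z$.

For fixed $Z$, there is a set $I$ of size at most $2n/\rho$ such that $\dist_I(\phi Z)^2\ge\rho/20$ for all $|\phi|\le n^{-1/2}$ outside $\mathcal E$. Indeed a random set works, by Chernoff's bound and a net of size $(n\sigma)^{O(1)}$. Condition on the edges inside $I^c$, which makes the rows in $I^c$ independent. By Esseen's inequality, each lands in a given interval of length $h$ with probability $O(h)$ times the right side of \eqref{peaks}.

For $\sigma\le\sqrt n$, use only the rows with error $O(\rho\sqrt n)$. The union bound is
$$O(w)^k\,O(w\rho^2n^{-\gamma})^{\kappa k/3}.$$
For $\sigma>\sqrt n$, use all rows in $I^c$. The bound is
$$O(w\sigma/\sqrt n)^k\,O(w^2\rho n^{\gamma+1/2}/\sigma)^{k-|I|}\,O(\rho/\sqrt n)^{\kappa k/3}.$$
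Both are at most $n^{-cn}$, since $\sigma^{|I|}\le e^n$.
\end{proof}

From now on $L=L_{V_0}$, and $X$ is the adjacency matrix between $V_0$ and $\Omega\cup\{0\}$, so that $b=X\1$. By concentration of $X^TX$, w.o.p.\ $|X\theta|\ge c\sqrt n|\theta|$ and $\CV=\operatorname{span}(\1,X)$ satisfies the hypothesis of Lemma \ref{dio}. Write $\mathsf K\theta=L^{-1}X\theta$ for the harmonic extension of $\theta\in\R^\Omega$, with value $0$ at the sink. Then $c|\theta|_\infty/n\le\spr(\mathsf K\theta)$ and $|\mathsf K\theta|_\infty\le|\theta|_\infty$.

For $J\subset\Omega$, a subscript or superscript $J$ will stand for $V_0\cup J$. The \emph{marks} in $A_J$ are the classes of $\be_v$ for $v\in J$ and of $x_p$ for $p\in\Omega\setminus J$. Put $\nu_0=\lceil20\log_2n\rceil$ and $R=t(\nu_0+1)$. Choose $R$ \emph{active} vertices $a\in\Omega\setminus J$ with multipliers $c_a=\pm2^\nu$, each exponent $0\le\nu\le\nu_0$ occurring $t$ times. Give them distinct inactive partners in $\Omega\setminus J$, and let $O$ be the rest of $\Omega$.

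Let $U_a$ be the set of vertices of $V_0$ adjacent to exactly one of $a$ and its partner. Let $\CG$ reveal everything except which of the two it is. Given $\CG$, these choices are independent fair coins. Put $r_a=X_O^TL^{-1}X_a$.

\begin{lemma}\label{fourier}
W.o.p.\ the following holds for all $\theta_a\in[-e^w,e^w]^O$. The sum of
$$\Big|\E\Big(\chi\big(\textstyle\sum c_ay_a\big)\,e\big(\sum\theta_a\cdot r_a\big)\Bigm|\CG\Big)\Big|$$
over all characters $\chi$ of $A_J$ is $n^{O(w)}$. It is at most $\exp(-w^8)$ if we omit the $\chi$ given by pairing with a combination of the marks in $O$ with coefficients at most $e^{2w}$.
\end{lemma}
\begin{proof}
W.o.p.\ all $|U_a\cap U_{a'}|\ge\kappa n$, and each vertex of $V_0$ lies in at least $ct$ sets $U_a$ of each exponent. A character is a vector $z$ modulo $1$ with $L_Jz\equiv0$. Its term is at most $\Psi(z)^2$, where
$$\Psi(z)=\exp\Big(-\sum_a\sum_{i\in U_a}\|c_az_i+(\mathsf K\theta_a)_i\|^2\Big).$$
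If $\|\xi\|\ge1/(8n)$, then $\|2^\nu\xi\|\ge1/4$ for some $\nu\le\nu_0$. So the $i$th factor of $\Psi$ is at most $e^{-ct}$ unless $z_i$ lies in one interval of length $1/(4n)$. Distinct characters differ by at least $1/(2n)$ in some coordinate. Hence
$$\sum_z\Psi(z)\le(4n)^w(1+4ne^{-ct})^n=n^{O(w)}.$$
It remains to show that $z$ is omitted if $\Psi(z)\ge\exp(-\rho^2/100)$. We may take all $c_a$ positive.

Fix $a_0$ of exponent $\nu_0$. Put $z'=z+2^{-\nu_0}\mathsf K\theta_{a_0}$ on $V_0$, and $h_a=\mathsf K(\theta_a-c_a2^{-\nu_0}\theta_{a_0})$. Then $c_az'+h_a$ is within $\rho/10$ of an integer vector on $U_a$. Lemma \ref{dio}, applied to the pairwise intersections, gives $\spr(h_a)\le n^\gamma$ at exponent $\nu_0$. It also gives $\spr(2h_a-h_{a'})\le n^\gamma$ when $c_{a'}=2c_a$. By downward induction, $\spr(h_a)\le n^\gamma$ for all $a$.

So $h_a$ is within $O(wn^\gamma)$ of $\CV$. There are therefore vectors $f_a$, from a fixed net of size $n^{O(w)}$, with $\|c_az'_i+f_{a,i}\|\le1/8$ for all $a$ and $i\in U_a$, apart from $n^{3\gamma}$ exceptional coordinates. These inequalities determine each ordinary $z'_i$ to within $n^{-20}$. Specify the exceptional coordinates directly. We find that $z'$ is within $n^{-20}$, in each coordinate, of one of $e^{\sqrt n}$ vectors $z^0$ that depend only on $X$.

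We have $Lz'\equiv X\theta$, where $\theta=z_J+2^{-\nu_0}\theta_{a_0}$ and $z_J$ is lifted to $[0,1)^J$. Round $\theta$ modulo $1$ to a point $\theta^0$ of an $n^{-20}$-net. Then all entries of $Lz^0-X\theta^0$ are within $n^{-18}$ of $\Z$. Suppose that two coordinates of $z^0$ differ modulo $1$ by more than $4n^{-18}$. Then some coordinate $j$ differs from half of the coordinates by more than $2n^{-18}$. Exposing the edges at $j$ last shows that our event has probability $e^{-cn}$. By a union bound, all $z'_i$ are within $5n^{-18}$ of one number $\beta$ modulo $1$.

Consequently all entries of $X(\theta-\beta\1)$ are within $n^{-16}$ of $\Z$. The rows of $X$ are independent, so another net argument shows that all entries of $\theta-\beta\1$ are within $n^{-15}$ of $\Z$. The sink entry is $-\beta$. Thus $\theta=k+O(n^{-15})$ with $k\in\Z^O$. Now $z$ has a lift $\hat z$ equal to $z_J-k_J$ on $J$, and to $\mathsf K(z_J-k)+O(n^{-15})$ on $V_0$. The integer vector $L_J\hat z+\sum_{p\in O\setminus J}k_px_p$ vanishes on $V_0$, and its entries on $J$ are at most $e^{2w}$. So $z$ is omitted.
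\end{proof}

We shall also use the following consequence of Bernstein's inequality. By \emph{Fej\'er noise of bandwidth $\Theta$} we mean independent coordinates on $\R/n^3\Z$ whose density is the Fej\'er kernel with frequencies up to $\Theta$. W.o.p.\ they are at most $e^t/\Theta$ in size.

\begin{lemma}\label{bern}
Let $r$ be a random vector of dimension at most $w$, and let $N_0\ge1$. Suppose that $|\E e(\theta\cdot r)|\le\exp(-w^8)$ whenever $N_0\le|\theta|_\infty\le\exp(w^6)$. After adding Fej\'er noise of bandwidth $\exp(w^6)$, its density $f$ satisfies $\int|\partial_if|=O(N_0)$.
\end{lemma}
\begin{proof}
Up to a remainder that is negligible in $C^1$, $f$ is a trigonometric polynomial with frequencies at most $N_0$. Apply Bernstein's inequality in $L^1$.
\end{proof}

\section{Treatment for a new vertex: nearly maximal entropy}\label{S5}

\subsection{Information and deficiency}
For functions $Y,Z$ of the graph, let $\ii(Y\mid Z)$ be $-\log\P(Y=y\mid Z=z,\omega)$, evaluated at the actual values. It lies in $[0,O(n^2)]$ and obeys the chain rule. By Markov's inequality, each of the following fails with probability at most $e^{-u}$.
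\begin{itemize}
\item $\ii(Y\mid Z,Z')\le\ii(Y\mid Z)+u$.
\item $\ii(Y\mid Z)\le\log K+u$ on the event that $Y$ lies in a set of size $K$ determined by $Z,\omega$.
\item $\ii(Y\mid Z)\ge\log K-u$ on any event $\mathcal E$ with $\max_y\P(Y=y,\mathcal E\mid Z,\omega)\le1/K$.
\end{itemize}
So the usual entropy inequalities hold pointwise, up to $O(u)$, and we use them freely. Unless stated otherwise, $u=t$.

Call $(J,P)$ \emph{admissible} if $P\subset\Omega\setminus J$, $|\Omega\setminus J|\ge M$ and $t\le m=|P|\le2M$. Call it \emph{regular} if also $P$ generates $A_J$ and every vertex of $V_0\cup J$ has at least $qM/2$ outside neighbors. A fixed admissible pair is regular w.o.p., and regularity passes to $(J\setminus Z,P\cup Z)$ for $Z\subset J$.

Put $S=S^J_{PP}$. For $x\in\Omega\setminus(J\cup P)$ and $v\in J$, the corresponding marks have lifts in $\Gamma$ given by
$$W_x=-S^J_{Px},\qquad W_v^*=-S^{J-v}_{Pv}/s,\qquad\text{where }s=\tau_J/\tau_{J-v}.$$
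Define the \emph{deficiencies}
\begin{align*}
d(x\mid J,P)&=\log\tau_J+m\log\ep-\ii(W_x\mid S),\\
d^*(v\mid J,P)&=\log\tau_J+m\log(\ep/s)-\ii(W^*_v\mid S),\\
\Delta(J,P)&=(m+1)\log\tau_J+\tbinom{m+1}2\log\ep-\ii(S).
\end{align*}
The real pairing of two marks is determined modulo $1$ by their classes, and approximately by $\omega$, hence exactly by both. So $(S,W_x)$ is equivalent to the matrix for $(J,P+x)$, and $(S,W_v^*)$ to the matrix for $(J-v,P+v)$. For $u\ge t$ this gives
\begin{equation}\label{chain}
\begin{aligned}
\Delta(J,P+x)&=\Delta(J,P)+d(x\mid J,P)+O(u),\\
\Delta(J-v,P+v)&=\Delta(J,P)+d^*(v\mid J,P)+O(u).
\end{aligned}
\end{equation}

\begin{prop}\label{entropy}
If $(J,P)$ is admissible, $|J|\ge w/2$ and $|P|\le M$, then w.o.p.\ $d(x\mid J,P)\le\tO(M^{15/16})$.
\end{prop}

We run the proof twice. The \emph{crude run} gives $\tO(M^{11/8})$ and does not use the next lemma. That lemma is deduced from the crude run in a larger window, and is then available in the \emph{sharp run}.

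\begin{lemma}\label{count}
There is an overwhelming event, determined by the edges meeting $V_0$, with the following property. Fix $E$ and $J$, and an isomorphism-invariant property that holds for a fraction $\beta(A)$ of the $w$-tuples in each form $A$. The probability that the event holds and the marks in $A_J$ have this property is at most $\exp(w^3)\sum_{|A|\le\X}\beta(A)/|A|$.
\end{lemma}
\begin{proof}
Use the crude run with $w$ in place of $M$ and with $P=\Omega$. By \eqref{chain} and \eqref{start} below, $\Delta\le\tO(w^{19/8})$. So w.o.p.\ $\mathsf R$ takes a value of probability at most $\exp(w^{5/2})\tau_{V_0}^{-w-1}$. The marked form determines $\mathsf R$ up to $n^{O(w^2)}$ choices, and $\tau_J\le n^w\tau_{V_0}$. Now sum over marked forms.
\end{proof}

The marks generate, so the rank is at most $w$. With \eqref{mass} we deduce that w.o.p., for all $E$ and $J$,
\begin{equation}\label{generic}
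\nc(A_J)=\X^{o(1)},\quad\text{and the marks satisfy no nontrivial relation with coefficients at most }\exp(w^5).
\end{equation}

\subsection{Local estimates}
Let $\Lambda_u=t^CM$ in the crude run and $\Lambda_u=t^C\sqrt{Mu}$ in the sharp run, for a large absolute $C$. Put $\Lambda=\Lambda_t$. Let $\CG_x$ reveal everything except how the edges from $V_0$ are split between $x$ and the sink.

\begin{lemma}\label{loc}
Fix $x$. Let $t\le u\le M$ and $\eta=\ep^k$ with $2\le k\le w^3$. Outside a single event of probability $O(e^{-ct})$, each of the following fails for a given regular $(J,P)$ with probability at most $n^{O(1)}e^{-u}$.
\begin{enumerate}
\item[(a)] $W_x$ and $W^*_v$ lie in cubes determined by $\omega$, of volumes at most $\ep^me^{\Lambda_u}$ and $(\ep/s)^me^{\Lambda_u}$. Also $d,d^*\ge-O(\Lambda_u)$.
\item[(b)] If $Z$ and $W$ are $\CG_x$-measurable, then $\ii([W\pm W_x]_\eta\mid Z)\ge m\log(\ep/\eta)-\Lambda_u$.
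\item[(c)] If $W'=W_x\pm W^*_v+k'$, where the sign and $k'\in\Z^P$ are determined by $E$, then
$$d(x\mid J,P)\le d^*(v\mid J,P)+\ii(W_v^*\mid S)-\ii(W_x\mid S,[W']_\eta)+O(\Lambda_u).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The center of $[\mathsf R]_\ep$ is $\mathsf R+Y$, where $Y$ is independent of $G$ and has independent centered entries on and above the diagonal. Replacing $\mathsf R$ by this center changes $S^J_{pp'}$ by
$$Y_{pp'}+\sum_{i\in J}(T_{ip}Y_{ip'}+T_{ip'}Y_{ip})+\sum_{i,i'\in J}T_{ip}T_{i'p'}Y_{ii'}+O(n^{O(1)}\ep^2),$$
where $T_{ip}=(L_J^{-1}x_p)_i$. The matrix $L_J^{-1}$ is nonnegative, and $L_J\1\ge(qM/2)\1$, so $0\le T_{ip}\le2/(qM)$. By Hoeffding's inequality, the change is at most $\ep/2+\tO(\ep\sqrt{u/M})$. This gives the cubes.

In the crude run, each cube contains at most $\tau_J$ points of $\Gamma$. In the sharp run, \eqref{generic} says that the dual lattice has no short vector. Poisson summation with a band-limited majorant then bounds the number of points by $O(\tau_J\vol)$. In either case the lower bounds follow.

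(b) Let $r=(X_p^TL^{-1}X_x)_{p\in\Omega-x}$, and let $U$ be the set of vertices adjacent to exactly one of $x$ and $0$. We have $|\E(e(\theta\cdot r)\mid\CG_x)|\le\exp(-\dist_U(\mathsf K\theta)^2)$. By Lemma \ref{dio}, Lemma \ref{bern} applies with $N_0=n^3$. So w.o.p.\ the density of the noisy $r$ is, at its actual value, at most twice its average on the $\ep$-cube. W.o.p.\ the noise does not change that cube.

Now $W_x$ is $r_P$ plus an affine function of $r_J$. The preimage of an $\eta$-cube, enlarged to allow for the noise, therefore has relative volume $O((\eta/\ep)^m)$. Given $\CG_x$ and the $\ep$-cube of $r$, the only remaining part of $\omega$ is $[\mathsf R_{xx}]_\ep$, which carries information $O(t)$.

(c) By the chain rule, conditionally on $S$,
$$\ii(W_x)=\ii(W_x\mid[W']_\eta)+\ii([W']_\eta)-\ii([W']_\eta\mid W_x).$$
By (b), the second term is at least $m\log(\ep/\eta)-\Lambda_u$. By (a), the third is at most $m\log(\ep/(s\eta))+O(\Lambda_u)$.
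\end{proof}

\begin{lemma}\label{wide}
Take active vertices and partners outside $J\cup P$, with signs determined by $E$. Let $x$ be an active vertex with $|c_x|=1$. Let $Y$ consist of $[W_x]_{\ep^2}$ and the cubes $[W_a]_\eta$ for $a\ne x$, where $\eta=\ep^{3\nu_0+4}$. Put $W=\sum c_aW_a$. Then w.o.p.
$$\ii(W\mid S,Y)\ge\log\tau_J+m\log\ep^2-O(\Lambda).$$
\end{lemma}
\begin{proof}
By Lemma \ref{fourier}, each value of $W$ has probability at most $n^{O(w)}/\tau_J$ given $\CG$. Given $\CG$, the pair $(Y,\omega)$ takes $\exp(\tO(w))$ values. This settles the crude run.

For the sharp run put $\eta'=\ep^{w^3}$. By Lemma \ref{loc}(a) and (b),
$$\ii([W]_{\eta'}\mid S,Y)\ge m\log(\ep^2/\eta')-O(\Lambda).$$
Averaging over the translation shows that w.o.p.\ $[W]_{\eta'}$ contains at least $e^{-t}\tau_J\eta'^m$ points of $\Gamma$. So it suffices to show that $W$ is nearly uniform on these points.

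Let $\mathcal C$ consist of $S$ and the part of $\omega$ that omits the rows of $\mathsf R$ outside $O$. It is $\CG$-measurable. Let $Y^*$ consist of $Y$ and the coarse entries of $\mathsf R$ between $O$ and $\Omega\setminus O$. The rest of $\omega$ carries information $O(R^2t)$ and may be ignored. Given $\CG$, $Y^*$ is a function of the $r_a$. We compute it after adding Fej\'er noise of bandwidth $e^w$ to them, which w.o.p.\ changes nothing.

Lemma \ref{fourier} now shows that $\tau_J\P(\sum c_ay_a=y,\,Y^*=y^*\mid\CG)$ is, up to $\exp(-w^7)$, a combination of the omitted characters with coefficients at most $1$. Average this over $\CG$ given $\mathcal C$. Consider a combination of marks that is not supported on $P$. At most $\X^{1/2}$ of its values have probability above $\X^{-1/2}$ given $\mathcal C$. By Lemma \ref{count}, w.o.p.\ every such combination avoids these values. Restricted to this event, its averaged term has $L^2$ norm at most $\X^{-1/4}$, by Parseval.

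What remains is a trigonometric polynomial in $W$ with gradient at most $\exp(w^3)$. It is essentially constant on $\eta'$-cubes. So, up to total variation $O(e^{-ct})$, $W$ is uniform in $\Gamma\cap[W]_{\eta'}$ given $\mathcal C$, $Y^*$ and this cube.
\end{proof}

\subsection{The evolution of the deficiency}
Let $\mathbf H(D,j_0,m_0)$ be the statement that w.o.p.\ $d(x\mid J,P)\le D$ whenever $(J,P)$ is admissible, $|J|\ge j_0$ and $|P|\le m_0$. We always take $D\ge\Lambda$. This statement implies that w.o.p.
\begin{equation}\label{start}
-\tO(1)\le\Delta(J,P)\le\tO(D)\qquad\text{if }|P|=t\text{ and }|J|\ge j_0+t^2.
\end{equation}
The lower bound follows from \eqref{mass}, since a form $A$ gives at most $|A|^t$ matrices $S$ compatible with $\omega$.

For the upper bound, remove $t^2$ vertices from $J$. Add them back in turn, followed by $P$. For $i\ge t$, let $\mathcal H_i$ consist of $\omega$ and the Schur complement on the first $i$ of these vertices. The class of the next vertex in the current group determines its vector $W$. So the hypothesis of Lemma \ref{zero} holds with $D+\tO(1)$. Hence each of the $t+1$ minors $\tau_J,\dots,\tau_{J\cup P}$ has information at least $\log\tau_J-\tO(D)$ given the earlier ones. All of them are functions of $S$.

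\begin{lemma}\label{total}
Assume $\mathbf H(D,j_0,m_0)$. If $(J,P)$ is admissible, $|J|\ge j_0+2Mt^4$ and $M^{7/8}\le|P|\le m_0$, then w.o.p.\ $\Delta(J,P)\le\tO(DM^{3/4}+\Lambda M^{5/4})$.
\end{lemma}
\begin{proof}
Order $\Omega$ at random. Let $J_j=\{v_1,\dots,v_j\}$ be its first $j$ vertices, and let $P_m=\{p_1,\dots,p_m\}$ be its last $m$. By symmetry it suffices to treat these sets. We use the ranges $|J|-Mt^4\le j\le|J|$ and $t\le m\le m_1=|P|-M^{3/4}$.

For given $j$ and $m$, reveal the edges meeting $V_0$, the translations, the vertices $v_1,\dots,v_j,p_1,\dots,p_m$, the edges among them, and their degrees. A hat denotes conditional expectation given all this. At least $M^{3/4}$ vertices remain, and they are exchangeable. Since informations are $O(n^2)$, an overwhelming inequality remains valid w.o.p.\ after taking hats.

Write $v=v_j$ and $d^*=d^*(v\mid J_j,P_m)$. Let $\hat d$ be the mean deficiency of a remaining vertex, and put $g=d^*-\hat d$. Write $H(\cdot)=\hat\ii(\cdot\mid S)$. For the active vertices $p_{m+1},\dots,p_{m+R}$ set
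$$\Pi=\sum_a\ii(W_a\mid S)-\ii((W_a)_a\mid S,W_v^*).$$
In entropy inequalities we may treat $W_v^*$ and the $W_a$ as independent, at a cost of $O(\hat\Pi+\Lambda)$.

The remaining neighbors of $v$ form a uniform subset, whose density is w.o.p.\ bounded away from $0$ and $1$. So toggling the edge $av$, while keeping the degree of $v$, changes probabilities by a bounded factor. It replaces $W_a$ by $W'_a=W_a+\epsilon_aW_v^*$, where $\epsilon_a=\pm1$ is determined by $E$. Thus we may also treat $W_a'$ as independent of $W_v^*$ and the other active vectors, at the same cost.

\emph{Step 1: deficiency forces a gain.} Put $Z_a=\epsilon_aW_a$. Apply Lemma \ref{loc}(c), take hats, and undo the toggle. The quantity being averaged is nonnegative up to the independence error, so the bounded change of measure gives
$$H(W_v^*+Z_b\mid[W_b]_\eta)-H(W_v^*)\le\mathsf g,\qquad\text{where }\mathsf g=C(g+C\hat\Pi+C^2\Lambda)\ge0.$$

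Give each vector a cube as side information. Write $\mathsf D(U,V)=H(U+V)-H(U)$, conditioning on the cubes of the vectors involved. For independent variables, submodularity gives
\begin{equation}\label{kv}
\mathsf D(U+V,Z)\le\mathsf D(V,Z).
\end{equation}
It follows that $\mathsf D(U,V+Z)\le\mathsf D(U,V)+\mathsf D(U,Z)$ and $\mathsf D(U,Z)\le\mathsf D(U,V)+\mathsf D(V,Z)$. Moreover
$$\mathsf D(U,2Z)\le\mathsf D(U,Z)+\mathsf D(U,-V)+\mathsf D(V,Z),$$
because each of $(U,Z)$ and $(U+Z-V,V+Z)$ determines $U+2Z$, and together they determine $(U,V,Z)$.

Let $\mathsf D_c(i,i')=\mathsf D(Z_a,cZ_b)$, with cubes of sides $\ep^i$ and $\ep^{i'}$, where $2\le i<i'$. The cube of $W_a$ is w.o.p.\ determined by $Z_a-Z_b$ and the cube of $W_b$. So it can be dropped from $\mathsf D_{-1}(i,i')$. Since $Z_a-Z_b=\epsilon_aW'_a-(W^*_v+Z_b)$, \eqref{kv} gives $\mathsf D_{-1}(i,i')=O(\mathsf g)$.

The other inequalities give $\mathsf D_1(i,i')=O(\mathsf g)$ for $i'\ge i+2$, and $\mathsf D_2(i,i')=O(\mathsf g)$ for $i'\ge i+3$. As $\mathsf D(2U,2V)=\mathsf D(U,V)$, we obtain $\mathsf D_{2^\nu}(2,3\nu_0+4)=O(\nu_0\mathsf g)$ for $\nu\le\nu_0$. Add these bounds over the active vertices. In the notation of Lemma \ref{wide},
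$$H(W\mid Y)-H(W_x\mid[W_x]_{\ep^2})=O(R\nu_0\mathsf g).$$
By Lemma \ref{wide} and Lemma \ref{loc}(b), the left side is at least $\hat d-O(\Lambda)$. Hence
\begin{equation}\label{gain}
g\ge t^{-2}(\hat d+d^*)-O(\hat\Pi+\Lambda).
\end{equation}

\emph{Step 2: the dependence is small on average.} Fix $j$. By the chain rule,
$$\Pi=\sum_{a=1}^R\big(d(p_{m+a}\mid J_j-v,P_{m+a-1}+v)-d(p_{m+a}\mid J_j,P_m)\big)+\tO(1).$$
All these deficiencies are $O(D)$ w.o.p. Truncate them, and apply Azuma's inequality in each class of $m$ modulo $R$. This lets us insert or remove hats in sums over $m$, at a cost of $\tO(D\sqrt M)$.

By \eqref{chain}, for each $a$ the first terms sum over $m$ to
$$\sum_md(p_{m+1}\mid J_j,P_m)+d^*_{j,m_1}-d^*_{j,t}+\tO(M+D).$$
The second terms sum to $\sum_md(p_{m+1}\mid J_j,P_m)+\tO(D\sqrt M)$. Therefore
\begin{equation}\label{pin}
\sum_m\hat\Pi\le Rd^*_{j,m_1}+\tO(D\sqrt M+M).
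\end{equation}

\emph{Step 3: contraction.} The two identities \eqref{chain} give
\begin{equation}\label{tel}
\Delta_{j+1,m}+d^*_{j+1,m}=\Delta_{j,m}+d(v_{j+1}\mid J_j,P_m)+O(t).
\end{equation}
By \eqref{start} and Lemma \ref{loc}(a), $-\tO(M\Lambda)\le\Delta_{j,m}\le\tO(MD)$. Summing \eqref{tel} shows that $\sum_j|d^*_{j,m_1}|=\tO(MD)$.

Put $\Phi_j=\sum_m(\Delta_{j,m}+d^*_{j,m})$ and $\mathsf e=D\sqrt M+M\Lambda$. By \eqref{chain}, \eqref{start} and Azuma's inequality,
$$\Phi_j/(2M)\le\sum_m(\hat d+d^*)+\tO(\mathsf e).$$
Combining this with \eqref{gain}, \eqref{pin} and \eqref{tel}, we get
$$\Phi_{j+1}\le\Big(1-\frac1{2Mt^2}\Big)\Phi_j+\tO(|d^*_{j,m_1}|+\mathsf e)+\sum_m\big(d(v_{j+1}\mid J_j,P_m)-\hat d\,\big).$$
For each $m$, the last terms are martingale differences in $j$. Iterate over the $Mt^4$ levels and use Azuma's inequality again. The result is $\Phi_{|J|}\le\tO(M\mathsf e)$. So some $m\ge m_1-M^{3/4}$ has $\Delta_{|J|,m}\le\tO(M^{1/4}\mathsf e)$. The remaining $O(M^{3/4})$ vertices of $P$ cost $O(D)$ each.
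\end{proof}

Lemma \ref{total} bounds the deficiency of an average vertex. The next lemma passes to a prescribed vertex, with an overwhelming probability bound.

\begin{lemma}\label{single}
$\mathbf H(D,j_0,m_0)$ implies $\mathbf H(D',j_0+3Mt^4,m_0-2M^{7/8})$, where
$$D'=\tO(DM^{-1/8}+\Lambda M^{3/8}+\Lambda_u),\qquad u=10M^{7/8}.$$
\end{lemma}
\begin{proof}
Fix $I\subset J$ of size $M^{7/8}$. Let $I'$ consist of its vertices adjacent to exactly one of $x$ and $0$. W.o.p.\ $|I'|\ge c|I|$. Choose a random $t$-subset $T\subset I'$, and exchange the edges to $x$ and $0$ on $T$. The new graph $G'$ has the law of $G$, and $T$ is still uniform given $G'$. With this value of $u$, we may use Lemma \ref{loc} and \eqref{chain} for all subsets of $I$ at once.

In $G'$ put $\Phi(Z)=\Delta(J\setminus Z,P\cup Z+x)$ for $Z\subset I$. Adding a vertex to $Z$ decreases $\Phi$ by at most $O(\Lambda_u)$. Lemma \ref{total} bounds $\Phi(I)$, and $\Phi(\emptyset)\ge-\tO(M\Lambda)$. So we can choose $D_1\ge\Lambda_u$, of the size stated for $D'$, such that $\Phi(Z)-\Phi(\emptyset)\le D_1|I'|/2$ for all $Z$.

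Let $Z$ maximize $\Phi(Z)-D_1|Z|$. Then $|Z|\le|I'|/2$, so with probability at least $1-2^{-t}$ there is a vertex $v\in T\setminus Z$. Put $Z'=(Z\cup T)-v$, $J'=J\setminus Z'$ and $P'=P\cup Z'$. By maximality,
$$\Phi(Z\cup T)-\Phi(Z')\le O(tD_1).$$
That is, $d^*(v\mid J',P'+x)\le O(tD_1)$ in $G'$.

At $(J',P')$ the two graphs have the same matrix $S$. Their vectors $W_x$ differ by $\pm W_v^*$ plus a known integer vector. Apply Lemma \ref{loc}(c), and condition on $W'$ itself instead of its cube. This gives $d(x\mid J',P')\le O(tD_1)$ in $G$.

Finally, the matrix for $(J',P')$ determines the matrix for $(J,P)$. Given the former and $\omega$, the two versions of $W_x$ determine each other. Hence $d(x\mid J,P)\le d(x\mid J',P')+\tO(u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
The statement $\mathbf H(n^2,0,2M)$ is trivial. Apply Lemma \ref{single} $O(1/a)$ times. This gives $D=\tO(M^{11/8})$ in the crude run, and $D=\tO(M^{15/16})$ in the sharp run.
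\end{proof}

\section{Treatment for a new vertex: proof of Proposition \ref{step}}\label{S6}

Let $V_0\cup J=[n-1-M]$, $P=[i]\setminus[n-1-M]$ and $x=i+1$. Let $\sigma,u\in\{0,1\}^P$ record the edges from $P$ to the sink and to $x$. Then $S=S_0+\diag\sigma$ and $W_x=W_0+u$. The pair $(\sigma,u)$ is independent of $S_0$, $W_0$ and the rest of $\omega$. The lattice $\Gamma$ does not depend on $\sigma$. Write $A_\sigma=\Gamma/S\Z^P$, let $v_p\in A_\sigma$ be the class of $\be_p$, and let $F_{\sigma,u}$ be the test function on $A_\sigma$.

By Proposition \ref{entropy} and Lemma \ref{loc}(a), w.o.p.\ $W_0$ lies in a known cube $\mathfrak B$ and takes a value of conditional probability at most $e^{o(M)}/(\tau_J\vol\mathfrak B)$. This event does not involve $\sigma$ or $u$. Let $\mathfrak B'$ be the concentric cube that is $1+1/M$ times as wide, and put
$$\|f\|_*^2=(\tau_J\vol\mathfrak B)^{-1}\sum_{W\in\Gamma\cap\mathfrak B'}|f(W)|^2.$$

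A \emph{character of twist $j$} on a form is a unimodular function with $\chi(y+y')=\chi(y)\chi(y')e(j\langle y,y'\rangle)$. On the cokernel of a matrix $L'$, these are the functions
\begin{equation}\label{twist}
y\mapsto e\big(\tfrac j2y^TL'^{-1}y+\xi\cdot y\big),\qquad L'\xi\equiv\tfrac j2\diag L'\pmod1.
\end{equation}
For each $j$ they form an orthonormal basis. Characters with distinct twists $|j|,|j'|\le N$ have inner product at most $(|A[j-j']|/|A|)^{1/2}=\X^{-1/2+o(1)}$.

Put $\beta=\exp(-n^{0.2})$ and $\Theta=\exp(n^{0.3})$. Write $F=F^0+\sum_{|j|\le N}F^{1,j}+F^2$, as follows.
\begin{itemize}
\item $F^0$ is the sum of the projections of $F$ onto the functions $e(kQ)$ with $|k|\le N/2$.
\item $F^{1,j}$ collects the other characters of twist $j$ whose coefficients have size at least $\beta$.
\item $F^2$ is the remainder.
\end{itemize}
Then $F^2$ has $L^2$ norm $O(N)$, and its coefficients of twist at most $N$ are at most $2\beta$. All the pieces are bounded by $\beta^{-2}$. The term $F^0$ is bounded pointwise by the sum in Proposition \ref{step}. By Cauchy--Schwarz, it suffices to prove that w.o.p.
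\begin{equation}\label{goal}
\max_\sigma\|\E_uF^2_{\sigma,u}(\cdot+u)\|_*\le e^{-cM},\qquad\max_{u,j}\|\E_\sigma F^{1,j}_{\sigma,u}(\cdot+u)\|_*\le e^{-cM}.
\end{equation}
The coarse data take at most $\exp(w^3)$ values. So Lemma \ref{count} lets us exclude, for all of them simultaneously, any property of the marks that has density at most $\beta^{1/2}$.

\subsection{Step 1: the uniform part}
Let $h$ be a product of Selberg majorants for $\mathfrak B'$, with bandwidth $M/\ep$ and integral $O(\vol\mathfrak B)$. For a function $f$ on $A_\sigma$, Poisson summation gives
$$\sum_{W\in\Gamma}h(W)f(W)=\tau_J\sum_{|k|_\infty\le N}\hat h(S^{-1}k)\,\E_yf(y)e(\langle k\cdot v,y\rangle).$$
Hence the square of the first norm in \eqref{goal} is $O(\E_{u,u'}\sum_k|T_k|)$, where
$$T_k=\E_yF^2_u(y)\overline{F^2_{u'}(y+b)}\,e(\langle k\cdot v,y\rangle),\qquad b=(u'-u)\cdot v.$$
The terms with $u=u'$ and $k=0$ contribute $O(N^2e^{-cM})$. For the others we average $|T_k|^2$ over uniform marks $v_p$.

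Suppose that $k$ is not a multiple of $u'-u$. Given $b$, the element $k\cdot v$ is uniform on a coset of a subgroup of index at most $(2N)^M$. Parseval bounds the average by $\X^{-1+o(1)}$.

Otherwise $k=j(u'-u)$ with $u\ne u'$, and $b$ is uniform. Write $e(j\langle b,y\rangle)=\chi(y+b)\bar\chi(y)\bar\chi(b)$ with $\chi$ of twist $j$. The average becomes
$$\sum_{\chi'\text{ of twist }j}|\langle F^2_u,\chi'\rangle|^2|\langle F^2_{u'},\chi'\rangle|^2=O(N^2\beta^2).$$
So w.o.p.\ all these $T_k$ are at most $\beta^{1/2}$, which proves the first bound. The same argument with $u=u'$ shows that $\|F^{1,j}_{\sigma,u}(\cdot+u)\|_*=O(1)$.

\subsection{Step 2: reduction to coincidences}
Fix $u$ and $j$. Take independent $\sigma,\sigma'$, and use primes for objects attached to $\sigma'$. Let $B=S'-S$, a diagonal matrix with support $\Sigma$. Let $L'$ be the matrix $L_i$ for $\sigma'$. Call the pair \emph{exceptional} if any of the following holds.
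\begin{enumerate}
\item One of the values $\pm1$ occurs fewer than twice in $B$.
\item The $v_p$ with $p\in\Sigma$ do not generate $A_{\sigma'}$.
\item The system $L'z\equiv\diag L'-L'\1\pmod2$ has a solution that vanishes on $\Sigma$.
\end{enumerate}
These events have probability $O(e^{-cM})$. Indeed, $\Sigma$ contains a random set $\Sigma_0$ of density $\min(q,1-q)$ that is independent of $L'$. So (2) follows from Lemma \ref{rank}. For (3), the equations outside $\Sigma_0$ leave at most $2^{c'M}$ candidates, for any fixed $c'>0$, by the same lemma. Each candidate prescribes the parities of all degrees in the graph induced on $\Sigma_0$, an event of probability at most $\max(q,1-q)^{|\Sigma_0|-1}$.

Thus w.o.p.\ the exceptional pairs contribute at most $e^{-cM}$ to the square of the second norm in \eqref{goal}.

Before expanding this square, majorize $\mathfrak B'$ by a Lipschitz function $h$ supported on a cube $1+1/M$ times as wide. Step 1 applies equally to that cube. Let $\chi$ and $\chi'$ occur in $F^{1,j}_{\sigma,u}$ and $F^{1,j}_{\sigma',u}$, and put $\mathsf q(W)=\frac j2W^T(S^{-1}-S'^{-1})W$. By \eqref{pair}, $\chi\bar\chi'e(-\mathsf q)$ is a character of $\Gamma$. It is therefore a character of $\Gamma/\Z^P$ times $e(\theta_0\cdot W)$, with $\theta_0\in[0,1)^P$.

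Approximate $h(W-u)e(\mathsf q(W)+\theta_0\cdot W)$ on $\R^P/\Z^P$ by its Fej\'er mean of degree $\Theta/2$. We see that the pair $\chi,\chi'$ contributes at most $\beta^9$ unless
\begin{equation}\label{coinc}
\chi(W)=\chi'(W)e(\mathsf q(W)+\theta\cdot W)\text{ on }\Gamma,\quad\text{for some }|\theta|_\infty\le\Theta.
\end{equation}
There are at most $\beta^{-4}$ pairs of characters. It remains to exclude \eqref{coinc} when $(\sigma,\sigma')$ is not exceptional.

Put $\lambda=2S\theta$. We claim that $\lambda$ does not vanish on $\Sigma$. Suppose it does. Evaluate \eqref{coinc} at $W=S\be_p=S'\be_p-B_{pp}\be_p$, with $\chi'$ written as in \eqref{twist}. This gives $\xi_p\equiv j/2$ for $p\in\Sigma$. If $j$ is even, then $\xi$ is a character vanishing on generators. So $\chi'=e(\frac j2Q)$, which was placed in $F^0$. If $j$ is odd, the same reasoning gives $2\xi\equiv0$. Then $2\xi-j\1$ solves the system in (3). This proves the claim.

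\subsection{Step 3: counting coincidences}
Choose $p\in\Sigma$ with $\lambda_p\ne0$, and another $p'$ with $B_{p'p'}=B_{pp}=\epsilon$. Put $P_1=P\setminus\{p,p'\}$. Subscripts $1$ and $2$ denote restriction to $P_1$ and to $\{p,p'\}$, extended by zero where necessary.

Let $S''=S'-B_2$, and let $S^*$ be obtained from $S''$ by adding $\epsilon$ at $(p,p)$. Both correspond to choices of sink edges. Write $\tau'',\tau^*,\tau'$ for the orders of the three forms, and put $C=S^{-1}$ and $C''=S''^{-1}$. By Lemma \ref{rank}, w.o.p.\ the marks in $P_1$ generate all these forms, since that condition involves only the sink edges at $p$ and $p'$.

The functions $\chi^2e(-jQ)$ and $\chi'^2e(-jQ')$ are ordinary characters. By \eqref{coinc} they can be written as $e(z\cdot W)$ and $e(z'\cdot W)$, with $z'=z-2\theta$ and with $Sz$ and $S'z'$ integral. Thus $\lambda\equiv Bz'\pmod1$. Put $z''=z'+C''\lambda_2$. Then $S''z''$ is integral, so $z''$ defines a character of $A''$.

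\emph{The block $C''_1$ determines this character up to $\X^{o(1)}$ choices.} First, it determines $C_1=(C_1''^{-1}-B_1)^{-1}$. Hence it determines $A_\sigma$ with its marks in $P_1$, and a list of at most $\beta^{-2}$ possibilities for $z_1\bmod1$. Next, $z-z''=C\lambda'$, where $\lambda'=\lambda_1+B_1C''\lambda_2$ is supported on $P_1$. We have $\lambda'\equiv B_1z''$, that is,
$$(I+B_1C_1)\lambda'\equiv B_1z_1\pmod1.$$
The matrix here is invertible, and $|\lambda'|\le n^{O(1)}\Theta$. So there are $\X^{o(1)}$ choices of $\lambda'$, and each determines $z''_1\bmod1$.

Let $D=I+\epsilon C''_2$. This matrix is positive definite, with $D_{11}=\tau^*/\tau''$ and $\det D=\tau'/\tau''$. Substituting $z'_2\equiv\epsilon\lambda_2$ gives
$$z''_2\equiv\epsilon D\lambda_2,\qquad z''^TS''z''-z'^TS'z'\equiv\epsilon r\pmod1,\qquad\text{where }r=\lambda_2^TD\lambda_2\in(0,\Theta^3].$$
So $b=\tau''(D\lambda_2)_p$, $c=\tau'\lambda_{p'}$ and $N_0=r\tau'\tau''$ are integers. Completing the square in $r$ yields
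\begin{equation}\label{binary}
N_0\tau^*=\tau'b^2+\tau''c^2.
\end{equation}
Given $C_1''$ and $\tau'$, there are $\X^{o(1)}$ choices for $A'$ and $\chi'$. Hence there are $\X^{o(1)}$ choices for the self-pairing $z'^TS'z'\bmod1$, and so for $N_0$.

For all but $\X^{5/6}$ values of $\tau'$, the field $\Q(\sqrt{-\tau'\tau''})$ has absolute discriminant at least $\X^{1/3}$. The element $\vartheta=\tau'b+c\sqrt{-\tau'\tau''}$ has norm $\tau'N_0\tau^*$. The ideal $\mathfrak a=(\vartheta,\tau'N_0)$ has norm at least $\tau'N_0$, and there are $\X^{o(1)}$ possibilities for it. Also $|\vartheta|^2\le\X\,\mathrm N\mathfrak a$. As a planar lattice, $\mathfrak a$ has minimum at least $\sqrt{\mathrm N\mathfrak a}$ and covolume at least $\X^{1/6}\mathrm N\mathfrak a/2$. So it contains $O(\X^{5/6})$ such points. In all, $C_1''$ confines $(\tau^*,\tau')$ to a set of $\X^{11/6+o(1)}$ pairs.

At most $\X^{11/12+o(1)}$ values of $\tau^*$ have more than $\X^{11/12}$ partners in this set. If $\tau^*$ is one of them, then $Q(v_p)$ in $A''$ lies in a set of size $\X^{11/12+o(1)}$ determined by the other marks. If it is not, the same holds for $Q(v_{p'})$ in $A^*$. By \eqref{collision} and \eqref{generic}, each property has density at most $\X^{-1/24+o(1)}$. Lemma \ref{count} excludes both. This proves \eqref{goal}, and with it Proposition \ref{step}.\qed

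\section{Treatment for the size of the group: proof of Proposition \ref{real}}\label{S7}

Let $\mathcal L_r$ be the law of $\log\tau(G)$ plus an independent uniform variable on $[-r,r]$. Write $r\sim r'$ if $\mathcal L_r$ and $\mathcal L_{r'}$ are $o(1)$ apart in total variation. By Janson's theorem, $\mathcal L_r$ approaches the law with density $\varphi_n$ if $r\to0$ slowly enough. It suffices to connect such an $r$ to $\delta$ in a bounded number of steps.

\emph{Fine scales.} Let $x=x_{n-1}$. Condition on everything except the split of edges between $n-1$ and the sink, and let $U$ be the set of free coordinates. We have $\tau(G)=\tau_{n-2}s$, where $s=\deg(n-1)-x^TL_{n-2}^{-1}x\asymp n$. Let $I$ be half of $U$, and let $u$ be the difference of two independent copies of $x_I$. Decoupling by Cauchy--Schwarz, as in \cite{CTV}, gives
$$|\E e(\theta s)|^2\le\E_u\exp\big(-\dist_{U\setminus I}(2\theta L_{n-2}^{-1}u)^2\big).$$
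Outside probability $e^{-cn}$, Lemma \ref{dio} applies to $\CV=\operatorname{span}(\1,b,u)$, and $\spr(2\theta L_{n-2}^{-1}u)\ge c|\theta|/n$. So Lemma \ref{bern} applies to $s$ with $N_0=n^{1.1}$. Hence $\delta\sim n^{-2.15}$.

\emph{Polynomial scales.} Suppose that, after some conditioning, $\log\tau(G)$ is a constant plus a sum of independent terms and an error. Suppose that the terms have size $O(r_0)$ and total variance at least $r_1^2$, and that the error is $O(r_0)$ in probability. The sum is within Wasserstein distance $O(r_0)$ of a Gaussian, by the Berry--Esseen theorem. So all scales $r$ with $r_0=o(r)$ and $r=o(r_1)$ are equivalent.

Adding a missing edge $ij$ multiplies $\tau(G)$ by one plus the effective resistance between $i$ and $j$. That resistance is $\sum_{k\ge0}u^T\mathsf N^ku$, where $\mathsf N$ is the normalized adjacency matrix, $u=\be_i/\sqrt{d_i}-\be_j/\sqrt{d_j}$, and $d_i$ is the degree. W.o.p.\ the nontrivial eigenvalues of $\mathsf N$ are $O(n^{-0.49})$, and all degrees and codegrees are within $n^{0.51}$ of their means. Taking three terms, the change in $\log\tau(G)$ is
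\begin{equation}\label{edge}
1/d_i+1/d_j+c'n^{-2}+O(n^{-2.4}),
\end{equation}
where $c'$ depends only on $q$. We use this in three ways, bounding the errors by the Efron--Stein inequality.

(i) Resample $k$ fixed edges, using terms $2/(qn)$ times their indicators. Then $r_0=\max(n^{-1},\sqrt k\,n^{-1.48})$ and $r_1\asymp\sqrt k/n$. Boundedly many choices of $k$ connect $n^{-0.99}$ to any larger scale that tends to $0$.

(ii) Fix a graph with about $nk/2$ edges and maximum degree $k$, where $k=1$ or $k=n^{0.1}$. Arrange its edges in vertex-disjoint pairs $e,e'$. Condition on all other edges, and on the number of edges present in each pair. Put $a_{ij}=1/d_i+1/d_j$, with degrees computed outside the fixed graph. Each pair with exactly one edge present contributes an independent term $\pm(a_e-a_{e'})/2$. With high probability, a positive proportion of the pairs give terms of size at least $n^{-3/2}$. So $r_0=\max(n^{-1.49},(k/n)^{3/2})$ and $r_1\gg\sqrt k/n$. This connects $n^{-1.48}$ to $n^{-0.96}$.

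(iii) For $n^{-2.2}\le r\le n^{-1.5}$, take a matching with $n^{0.9}$ pairs. Resample only $n^{0.1}$ pairs that have exactly one edge present and satisfy $|a_e-a_{e'}|\asymp r$. To see that these exist, condition on the edges among the vertices involved, which makes their degrees independent. If $r\ge Cn^{-2}$, ask that the two degree sums differ by about $rn^2$. Otherwise, ask that they agree, that one degree difference lie in $[2,3]\sqrt{rn^3}$, and that the other be at most $\sqrt{rn^3}$. By the binomial local limit theorem, each pair qualifies with probability $\gg n^{-0.7}$. Now $r_0=r$ and $r_1\asymp rn^{0.05}$. This connects $n^{-2.19}$ to $n^{-1.46}$.

The four ranges overlap, which completes the proof.\qed

\section{Further remarks and directions}
Theorem \ref{main} holds in total variation. We have not proved an asymptotic formula for $\P(S_G\simeq B)$ for each individual group $B$. Such probabilities are about $n^{-n}$, far below our error terms. We also have no rate in Proposition \ref{real}, and we have kept $q$ fixed. It would be interesting to treat sparse graphs, and to include the canonical pairing on $S_G$.

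\end{document}
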